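# LINEARLY REINFORCED RANDOM WALKS ON A THICK TUBE

Claude

*Autonomous unpublished manuscript*

We determine the localization length of linearly reinforced walks on the tube $\mathbb Z\times(\mathbb Z/w\mathbb Z)^{d-1}$, $d\ge3$, as $w\to\infty$ with the reinforcement kept fixed. For the vertex-reinforced jump process, at every weight for which it is transient on $\mathbb Z^d$, this length is $(\sigma+o(1))w^{d-1}$, where $\sigma$ is the effective conductivity of the random environment on $\mathbb Z^d$. This is the Thouless relation for the $H^{2|2}$ model. Below the critical weight the length is $o(w^{d-1})$. The Thouless relation also holds for the edge-reinforced random walk with large initial weights. The proof combines a Gaussian bound for the environment with estimates for electric networks.

**1. Introduction.** A linearly reinforced walk prefers the places it has already used, in proportion to how much it has used them. The two main examples are the edge-reinforced random walk (ERRW) of Diaconis and the vertex-reinforced jump process (VRJP). Both are mixtures of reversible Markov chains. Sabot and Tarrès [15] identified the mixing measures in terms of the supersymmetric sigma model $H^{2|2}$, a simplified model for electrons in a disordered conductor.

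Merkl and Rolles [11] proved that the environment of the ERRW on a ladder decays exponentially. Wider one-dimensional graphs were treated in [12] for the ERRW and in [5] for the VRJP. On $\mathbb Z^d$, $d\ge3$, both walks are recurrent for strong reinforcement [2, 15] and transient for weak reinforcement [6, 7, 15]. Poudevigne [13] showed that there is a single transition point.

A tube of width $w$ lies between these two situations. The walk is localized for every $w$, but the tube converges locally to $\mathbb Z^d$. How does the localization length grow with $w$, and does it detect the phase transition? For disordered wires, Thouless [18] predicted that the localization length is, up to a universal factor, the bulk conductivity times the area of the cross section. Efetov and Larkin [8] derived this from a sigma model, treating the field as constant across the wire. For the VRJP on $\mathbb Z$ with weights tending to infinity, the corresponding statement is contained in [10].

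In this article we prove Thouless' prediction for the VRJP in the whole transient phase. Since the reinforcement is fixed, the environment fluctuates strongly on every cross section, and the conductivity differs from the bare weight. The main task is to bound the localization length from below. This requires control of the environment arbitrarily far along the tube, where it has become exponentially small.

1.1. *Results.* In the ERRW with initial weights $a>0$, the walker leaves its position along an edge $e$ with probability proportional to $a$ plus the number of earlier crossings of $e$. The VRJP with weights $(W_e)$ jumps from $x$ to $y$ at rate $W_{xy}\theta_y(t)$, where $\theta_y(t)-1$ is the time spent at $y$ up to time $t$. If the $W_e$ are independent Gamma$(a,1)$ variables, the jump chain of the VRJP is the ERRW [15]. Thus the $W_e$ will always be i.i.d., either constant or Gamma distributed.

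Fix $d\ge3$. For $w\ge3$, let
$$\mathbb T=\mathbb Z\times(\mathbb Z/w\mathbb Z)^{d-1},\qquad N=w^{d-1}.$$
The walk starts at the origin $o$. Let $k_t(e)$ count the crossings of $e$ among the first $t$ jumps, and let $n(e)$ be the first coordinate of an endpoint of $e$. Fix an edge $e_0$. The *localization length* is the number $\xi_w\in(0,\infty)$ such that almost surely
$$\lim_{|n(e)|\to\infty}\frac1{|n(e)|}\log\lim_{t\to\infty}\frac{k_t(e)}{k_t(e_0)}=-\frac1{\xi_w}.\tag{1.1}$$
Its existence is shown in Lemma 2.4.

On $\mathbb Z^d$, Sabot and Zeng [17] constructed from a random potential $\beta$ a stationary field $\psi$, which is positive exactly when the walk is transient; see Section 2.1. The *effective conductivity* of the conductances $c_{xy}=W_{xy}\psi(x)\psi(y)$ is
$$\sigma=\inf_f E\sum_{i=1}^d c_{0,e_i}\,(\delta_{i1}+f\circ\tau_{e_i}-f)^2.\tag{1.2}$$
Here $\tau_x$ is the shift, and $f$ ranges over the bounded *local* functions, that is, those depending on finitely many $\beta_x$ and $W_e$. Let $W_c=W_c(d)$ be the critical weight of the VRJP on $\mathbb Z^d$.

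THEOREM 1.1. *Consider the VRJP with constant weight $W$.*

(a) *If it is transient on $\mathbb Z^d$, in particular if $W>W_c$, then $0<\sigma<\infty$ and*
$$\lim_{w\to\infty}\frac{\xi_w}{w^{d-1}}=\sigma.\tag{1.3}$$

(b) *If $W<W_c$, then $\xi_w/w^{d-1}\to0$.*

In particular, the decay rates on tubes determine the critical weight of $\mathbb Z^d$.

THEOREM 1.2. *There is $a_0(d)<\infty$ such that for the ERRW with $a\ge a_0$, one has $0<\sigma<\infty$ and (1.3).*

Two cases are not covered: a recurrent VRJP at $W=W_c$, and the ERRW with $a<a_0$. For the latter, the Gamma weights lack the negative moments that our estimates use.

1.2. *Overview of the proofs.* Section 2 expresses $1/(2\xi_w)$ as the decay rate of a positive martingale $M_n$, obtained by revealing the tube level by level. Contracting cross sections to points bounds this rate from below.

Section 3 provides moment bounds on $\mathbb Z^d$. In Section 4 they are transferred to pieces of the tube of length $N^{0.98}$, which are much longer than they are wide. We deduce a one-sided Harnack inequality. It limits the effect of everything behind such a piece, however atypical, on its front end.

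Consequently, the logarithmic loss of $M_n$ over $N^{0.95}$ levels is asymptotically at most half the electric resistance of these levels, uniformly in $n$. Section 5 computes this resistance by homogenization. Section 6 completes the proofs; there, Theorem 1.1(b) is derived from a differential inequality for the mean conductance.

**2. The random environment on a tube.** We write $\mathrm{IG}(K)$ for the inverse Gaussian law with density $\sqrt{K/2\pi}\,s^{-3/2}e^{-K(s-1)^2/2s}$. For $Y\sim\mathrm{IG}(K)$, $\lambda\ge-K/2$ and $p\in\mathbb N$, we have the standard formulas
$$Ee^{-\lambda Y}=e^{K-\sqrt{K^2+2\lambda K}},\qquad EY^{-p}=EY^{p+1}\le C_p(1+K^{-p}),\tag{2.1}$$
$$E[-\log Y]=\int_0^\infty\frac{e^{-s}\,ds}{2K+s}\ge\frac1{2K+1}.\tag{2.2}$$
Moreover $EY=1$, $EY^2=1+1/K$, and $EY^p$ is a polynomial in $1/K$ with constant term 1.

2.1. *A random Schrödinger operator.* Consider a connected, locally finite graph with weights $W_e>0$. Given a potential $\beta$, let $H=2\beta-W$. For a finite proper set $U$ of vertices, put
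$$G_U=(H_{U\times U})^{-1},\qquad\eta^U_x=\sum_{y\notin U}W_{xy},\qquad\psi_U=G_U\eta^U.$$
Outside $U$ we set $G_U=0$ and $\psi_U=1$. Let $\mathcal F_U$ be generated by $\beta_U$ and the weights. For random weights, the statements of this subsection hold conditionally on them.

THEOREM 2.1 ([15, 16, 17]). *There is a random potential $\beta$ such that all $H_{U\times U}$ are positive definite, all $G_U$ have nonnegative entries, and the following hold.*

(a) *The law of $\beta_U$ depends only on $W_{U\times U}$ and the boundary field $\eta^U$. Restrictions of $\beta$ to sets at distance at least 2 are independent. With $W_x=\sum_yW_{xy}$, one has $W_x/(2\beta_x)\sim\mathrm{IG}(W_x)$; thus $E[2\beta_x]=1+W_x$.*

(b) *Let $V\subset U$. Given $\mathcal F_V$, the Schur complement $H-WG_VW$ on $U\setminus V$ has the law in (a) for the off-diagonal weights $\check W=W+WG_VW$ and the boundary field $\check\eta=\eta^U+WG_V\eta^U$.*

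(c) *For $k\in[0,\infty)^U$, one has $E\exp(-\langle k,\psi_U-1\rangle-\frac12\langle k,G_Uk\rangle)=1$.*

(d) *The vector $t=\log\psi_U$ has the density*
$$(2\pi)^{-|U|/2}\exp\Big(-\sum_{\{x,y\}}W_{xy}(\cosh(t_x-t_y)-1)-\sum_{x\in U}t_x\Big)\sqrt{\det\Delta_U},$$
*where $\Delta_U$ is the Laplacian with conductances $c^U_{xy}=W_{xy}\psi_U(x)\psi_U(y)$, grounded outside $U$.*

(e) *On a finite graph, let $U$ consist of all vertices but $b$. The VRJP from $b$, run on the clock $\sum_x(\theta_x^2-1)$, is a mixture of Markov processes with jump rates $\frac12W_{xy}\psi_U(y)/\psi_U(x)$.*

(f) *On an infinite graph, $G=\lim G_U$ and $\psi=\lim\psi_U$ exist and are finite. If $\psi\equiv0$ a.s., the jump chain from $o$ is a mixture of recurrent chains with conductances $W_{xy}G(o,x)G(o,y)$. On $\mathbb Z^d$ with i.i.d. weights, either this happens, or $\psi>0$ a.s. and the walk is transient.*

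By (b) and (c), $\psi_U$ is a mean-one martingale in $U$, its covariance matrix is $EG_U$, and
$$P[G_U(x,x)>t]\le Ct^{-1/2}.\tag{2.3}$$
Let $B\subset U$, take $V=U\setminus B$ in (b), and put $K_U(B)=\sum_{x\in B}\check\eta_x$. On $B$ we have $\psi_U=G_U\check\eta$. Applying (c) to multiples of $\check\eta$ gives
$$\langle\check\eta,\psi_U\rangle/K_U(B)\sim\mathrm{IG}(K_U(B))\quad\text{given }\mathcal F_{U\setminus B}.\tag{2.4}$$
In particular, each $\psi_U(x)$ is a mixture of inverse Gaussian variables.

We need a version of (c) for vectors of either sign.

LEMMA 2.2. *Let $V\subset U$, and let $k\in\mathbb R^{U\setminus V}$ be $\mathcal F_V$-measurable. Put $X=\langle k,\psi_U-1\rangle$ and $Q=\langle k,G_Uk\rangle$. Then $Ee^{X-Q/2}\le1$, and for $s,q>0$,*
$$P[|X|\ge s,\ Q\le q]\le2e^{-s^2/2q}.\tag{2.5}$$

PROOF. Add the vertices of $U\setminus V$ one at a time. When $z$ is added to a set $A$, block inversion gives
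$$\psi_{A\cup z}=\psi_A+(Y-1)h,\qquad G_{A\cup z}=G_A+(Y/K)hh^t,$$
where $h=\delta_z+G_AW_{\cdot z}$, $K=K_{A\cup z}(\{z\})$ and $Y=\psi_{A\cup z}(z)$. With $b=\langle k,h\rangle$, (2.4) and (2.1) yield
$$E[e^{b(Y-1)-b^2Y/2K}\mid\mathcal F_A]=e^{K-b-|K-b|}\le1.$$
This proves the first claim. Applying it to $\pm(s/q)k$ gives (2.5). □

LEMMA 2.3. *Let $F\ge0$ be convex and $k\in[0,\infty)^U$. Then $EF(\langle k,\psi_U\rangle)$ does not increase if weights are increased, if edges are added, or if a set $B\subset U$ is contracted to one vertex with coefficient $\sum_Bk_x$.*

PROOF. The first two claims are Poudevigne's monotonicity theorem [13]. For the third, add the weight $t$ between all pairs in $B$. The law of $\beta_{U\setminus B}$ is the same for all $t$ and for the contracted graph. Condition on $\beta_{U\setminus B}$. The weighted mean $m$ in (2.4) then has the law of the field at the contracted vertex, and $\psi_U$ is a fixed affine function of its values on $B$.

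Divide the equations $(H-WG_{U\setminus B}W)\psi_U=\check\eta$ by $\psi_U(x)$, sum over $x\in B$ and take expectations. By Theorem 2.1(a), (b) and $E\psi_U(x)^{-1}\ge1$,
$$t\sum_{\{x,y\}\subset B}E\Big[\frac{\psi_U(x)}{\psi_U(y)}+\frac{\psi_U(y)}{\psi_U(x)}-2\Big]\le|B|.$$
Hence $\psi_U(x)/m\to1$ in probability for $x\in B$ as $t\to\infty$. Fatou's lemma finishes the proof. □

2.2. *The decay rate.* Let $T_n=\{x\in\mathbb T:x_1=n\}$ be the $n$th level. The *segment* $S(m,n)=\{m<x_1<n\}$ has length $n-m$ and *faces* $T_m$, $T_n$. Its boundary field is the sum of a part $\eta^-$ from the left face and a part $\eta^+$ from the right face. Put
$$K_{m,n}=\langle\eta^-,G_{S(m,n)}\eta^+\rangle.$$
For $S=S(m,n)$, the function $G_S\eta^+/\psi_S$ is the voltage in the network $c^S$ with boundary values 0 on the left and 1 on the right. Thus $K_{m,n}$ is the effective conductance between the faces.

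We also use the half-tube $\{x_1\ge0\}$, with its own potential. There we set
$$U_n=\{0\le x_1<n\},\qquad M_n=\psi_{U_n}(o).$$
By Theorem 2.1(a), segments $S(m,n)$ with $m\ge0$ carry the same law in the half-tube as in $\mathbb T$. For $n\ge1$ and $\ell\ge2$,
$$M_{n+\ell}/M_n=\langle\nu_n,\psi_{U_{n+\ell}}\rangle,\qquad\nu_n(z)=G_{U_n}(o,z-e_1)W_{z-e_1,z}/M_n,\tag{2.6}$$
where $\nu_n$ is an $\mathcal F_{U_n}$-measurable probability measure on $T_n$.

LEMMA 2.4. *The limit $\gamma_w=-\lim_nn^{-1}E\log M_n$ exists and is finite. For every $\ell\ge2$,*
$$\ell\gamma_w\ge E[(2K_{0,\ell}+1)^{-1}]>0.\tag{2.7}$$
*Furthermore, (1.1) holds with $\xi_w=1/(2\gamma_w)$.*

PROOF. Let $o_n=ne_1$. The path expansion of $G$ gives $G(x,z)G(y,y)\ge G(x,y)G(y,z)$. Hence $\log[G(o_n,o_n)/G(o_m,o_n)]$ is a stationary subadditive array. For neighbors $x,x'$ we have
$$G(x,x)\ge\frac1{2\beta_x},\qquad G(x,z)\ge\frac{W_{xx'}}{2\beta_x}G(x',z),\qquad G(x,z)^2\le G(x,x)G(z,z),\tag{2.8}$$
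and likewise for $G_U$ when $x,x'\in U$. With (2.3), these bounds give integrability. By Kingman's theorem, $n^{-1}\log G(o,o_n)$ converges a.s. and in $L^1$ to a finite constant $-\gamma_w$. By (2.8), the Borel–Cantelli lemma and reflection symmetry, $|x_1|^{-1}\log G(o,x)\to-\gamma_w$ a.s.

Split a path from $o$ to $o_n$ at its first visit to $T_n$ and its last earlier visit to $T_0$. This gives
$$G(o,o_n)\le K_{0,n}\max_{y\in T_0}G(o,y)\max_{z\in T_n}G(z,o_n).$$
Conversely, $K_{0,n}\le\langle\eta^-,G\eta^+\rangle$. In the half-tube, $M_n/K_{0,n}$ is a weighted mean of $G_{U_n}(o,y)$, $y\in T_0$. By (2.3) and (2.8), the expected logarithms of $G(o,o_n)$, $K_{0,n}$ and $M_n$ therefore differ by amounts bounded in $n$.

To prove (2.7), condition on $\mathcal F_{U_n}$ in (2.6) and contract $T_n$. The field at the contracted vertex has the mixed law $\mathrm{IG}(K_{n,n+\ell})$. Lemma 2.3 with $F(s)=s-1-\log s$ and (2.2) give
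$$E[-\log(M_{n+\ell}/M_n)]\ge E[(2K_{0,\ell}+1)^{-1}].$$
Thus $G(o,\cdot)$ decays exponentially, so $\psi\equiv0$ on $\mathbb T$. Theorem 2.1(f) and the ratio limit theorem for recurrent chains give (1.1). □

**3. Moment bounds on $\mathbb Z^d$.** Consider the condition
$$E[W_e^p+W_e^{-p}]<\infty,\qquad\sup_{U\subset\mathbb Z^d\text{ finite}}E[\psi_U(0)^p+\psi_U(0)^{-p}]<\infty.\tag{M$_p$}$$
For large weights, bounds of this kind go back to [6, 7, 17]. Integrability closer to the transition was studied in [3, 14]. We prove the versions that we need. By (2.1) and (2.4), it suffices to bound either the positive or the negative moments of $\psi_U(0)$.

PROPOSITION 3.1. *If the VRJP with constant weight $W$ is transient on $\mathbb Z^d$, then $(\mathrm M_p)$ holds for all $p$.*

PROOF. Let $F(s)=(E\psi(0)-s)_+$, noting that $E\psi(0)>0$. Let $B$ be a box around 0. By the martingale property, for $U\supset B$,
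$$EF\Big(|B|^{-1}\sum_B\psi_U\Big)\le EF\Big(|B|^{-1}\sum_B\psi\Big)=:\varepsilon_B.$$
The ergodic theorem gives $\varepsilon_B\to0$ as $B\uparrow\mathbb Z^d$.

Contract $B$ to a vertex $b$ and the complement of $U$ to a vertex $\partial$. Let
$$K=K_U(B)=W_{b\partial}+(WG_{U\setminus B}W)_{b\partial}.$$
The field at $b$ has the mixed law $\mathrm{IG}(K)$. By Lemma 2.3, the mean of $F$ under this law is at most $\varepsilon_B$, also after any increase of the weights. On the other hand, the mean of $F$ under $\mathrm{IG}(K)$ is bounded away from zero for $K$ in any interval $(0,K_0]$. Hence, given $q>0$, we can fix $B$ such that
$$Ee^{-K}\le q\quad\text{for all }U\supset B\text{ and all increased weights}.\tag{3.1}$$

Run the VRJP from $b$ on the contracted graph. In the environment of Theorem 2.1(e), excursions from $b$ that reach $\partial$ start at rate $KY/2$. Here $Y$ is the field at $\partial$, which has law $\mathrm{IG}(K)$ given $K$, by (2.4). Thus (2.1) gives
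$$P[\partial\text{ is not visited before }\theta_b=t]=Ee^{-(t^2-1)KY/2}=Ee^{-(t-1)K}.\tag{3.2}$$
When $\theta_b$ reaches $2^j$, the walker is at $b$. After dividing the local times by their current values $\theta_x$, the future is a VRJP with weights $W_{xy}\theta_x\theta_y\ge W_{xy}$. By (3.1) and (3.2) with $t=2$, the conditional probability that $\theta_b$ doubles again before $\partial$ is visited is at most $q$. Therefore $Ee^{-(2^j-1)K}\le q^j$, so that $P[K\le2^{-j}]\le e\,q^j$.

For $q<2^{-2p}$ this bounds $EK^{-2p}$ uniformly in $U$. By (2.1), it also bounds $Em^{-2p}$, where $m$ is the weighted mean (2.4) of $\psi_U$ over $B$ in the original graph. Since $\psi_U(x)\ge W\psi_U(y)/(2\beta_x)$ for neighbors, $m/\psi_U(0)$ has bounded moments of all orders. The Cauchy–Schwarz inequality now bounds $E\psi_U(0)^{-p}$ for $U\supset B$, and Jensen's inequality covers all other $U$. □

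PROPOSITION 3.2. *For every $p$, Gamma$(a,1)$ weights satisfy $(\mathrm M_p)$ when $a$ is large enough.*

PROOF. Benjamini, Pemantle and Peres [4] constructed, for $d\ge3$, a law $\mu$ on paths from 0 with steps $e_1,\dots,e_d$ such that the number of edges shared by two independent paths has an exponential tail. Stop the paths when they leave $U$. Given the weights, let $A_e\sim\mathrm{IG}(W_e)$ be independent. We claim that
$$E\psi_U(0)^p\le E\Big(\int\prod_{e\in\pi}A_e\,\mu(d\pi)\Big)^p.\tag{3.3}$$

Treat the vertices $x\in U$ in increasing order of $\sum_ix_i$, starting from the linear functional $\psi_U(0)$. Delete all remaining edges at $x$ except the $d$ edges $\{x,x+e_i\}$. Split $x$ into $d$ leaves, one on each of these edges. Give each leaf the part of the coefficient of $x$ that comes from paths continuing along its edge. By Lemma 2.3, these operations do not decrease the $p$th moment.

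By Theorem 2.1(a), (b), the field at a leaf attached to $y$ by an edge $e$ equals $A_e$ times the field at $y$. Moreover, $A_e$ is independent of the remaining field, whose law is that of the graph without the leaf. So we may condition on these $A_e$ and continue. This proves (3.3).

Let $\lambda=EA_e^p$. Expanding (3.3) and using Hölder's inequality bounds it by $E\lambda^{p^2|\pi\cap\pi'|}$, with $\pi,\pi'$ independent paths. Since $\lambda\to1$ as $a\to\infty$, this is finite for large $a$. □

**4. The environment in a long segment.** Put
$$r=\lfloor w/3\rfloor,\qquad\ell=\lfloor N^{0.95}\rfloor,\qquad L=\lfloor N^{0.98}\rfloor.$$
Note that $w\ll\ell\ll L\ll N$.

We say that events hold *with high probability* (w.h.p.) if for every $A$ there is $p=p(A,d)$ such that, under $(\mathrm M_p)$, they fail with probability $O(N^{-A})$ as $w\to\infty$. Borrowing notation from [9], we write $X\prec Y$ if $X\le N^\delta Y$ w.h.p. for every $\delta>0$; here $p$ may also depend on $\delta$. All such bounds are uniform in the vertices and segments involved, so they survive unions over polynomially many of them. The final argument uses only finitely many pairs $(A,\delta)$, and hence only one condition $(\mathrm M_{p_0})$ with $p_0=p_0(d)$.

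4.1. *Electric networks.* The Green function of the network $c^U$ is
$$g_U(x,y)=\Delta_U^{-1}(x,y)=\frac{G_U(x,y)}{\psi_U(x)\psi_U(y)}.$$
Let $\mathcal E$ denote the Dirichlet form of this network. For $v$ vanishing outside $U$,
$$\langle\rho,v\rangle^2\le\langle\rho,g_U\rho\rangle\,\mathcal E(v).\tag{4.1}$$

LEMMA 4.1. *Let $U$ be contained in a segment $S$, and suppose that $c^U\ge1/D$ on all edges meeting $U$. Let $J$ be the set of vertices of $U$ within distance $s$ of the right face of $S$.*

(a) *If $\rho$ is a subprobability measure on $J$ with $\max\rho\le\alpha$, then $\langle\rho,g_U\rho\rangle\le D(C\alpha^{1/3}+s/N)$.*

(b) *If $U=S$, $\rho$ is a probability measure on one level with $\max\rho\le\alpha$, and $u$ is uniform on that level, then $\langle\rho-u,g_S(\rho-u)\rangle\le CD\alpha^{1/3}$.*

(c) *If every path in $U$ from $x$ to $y$ contains at least $j$ vertices of $J$, then $g_U(x,y)\le D(Cj^{-1/3}+s/N)$.*

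PROOF. By Rayleigh's principle, it suffices to prove (a) and (b) for $U=S$ and unit conductances. The heat kernel is then a product $p_t\otimes q_t$. Here $p_t\le C(1+t)^{-1/2}$ is the killed kernel of an interval, and $q_t$ is the kernel of the torus. As $d-1\ge2$, we have $q_t\le N^{-1}+C(1+t)^{-1}$.

The time integral of $p_t/N$ is at most $s/N$ on $J\times J$, and this term cancels in (b). The remaining term satisfies
$$\langle\rho,p_t\otimes(q_t-N^{-1})\rho\rangle\le\min\{\alpha,C(1+t)^{-3/2}\}.$$
Its integral is at most $C\alpha^{1/3}$.

For (c), let $t=g_U(x,y)>0$. By the maximum principle, there is a path from $y$ to $x$ on which $g_U(x,\cdot)\ge t$. Let $\rho$ be uniform on $j$ of its vertices in $J$. The function $v=\min\{g_U(x,\cdot),t\}$ has $\mathcal E(v)\le t$. Thus (4.1) gives $t^2\le t\langle\rho,g_U\rho\rangle$, and (a) applies. □

4.2. *Comparison with $\mathbb Z^d$.* For a segment $S$ and $x\in S$, let $S^x$ be the intersection of $S$ with the box of radius $r$ around $x$. For large $w$, the field $\psi_{S^x}$ has the same law as the field of a subset of $\mathbb Z^d$.

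PROPOSITION 4.2. *There is $\kappa=\kappa(d)>0$ such that, for every segment $S$ of length at most $2L$, w.h.p.*
$$\Big|\frac{\psi_S(x)}{\psi_{S^x}(x)}-1\Big|\le N^{-\kappa}\quad\text{for all }x\in S.\tag{4.2}$$
*In particular, $\psi_S^{\pm1}\prec1$ and $(c^S)^{\pm1}\prec1$.*

PROOF. Choose $\kappa$ with $3\kappa<\min\{0.02,1/(9(d-1))\}$. Let $D=N^\delta$ with $\delta$ small, and let $S_n=S(0,n)$ for $n\le2L$. W.h.p., all of the following lie in $[1/D,D]$:

- the weights of the edges meeting $S_{2L}$;
- the values of all the fields $\psi_{S_n^x}$;
- the values $\psi_{S_n}(z)$ for $z\in T_{n-1}$.

For the first two items this follows from $(\mathrm M_p)$. For the third, use (2.1), (2.4) and $K_{S_n}(\{z\})\ge W_{z,z+e_1}$.

Fix $n$ and $x$, and write $S=S_n$, $B=S^x$. The expression inside the absolute value in (4.2) equals $X=\langle\nu,\psi_S-1\rangle$, where
$$\nu(z)=\sum_{y\in B}g_B(x,y)c^B_{yz},\qquad z\in S\setminus B.$$
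This is an $\mathcal F_B$-measurable subprobability measure. Put $Q=\langle\nu,G_S\nu\rangle$. By (2.5), w.h.p. the implication
$$Q\le N^{-3\kappa}\ \Longrightarrow\ |X|\le N^{-\kappa}\tag{4.3}$$
holds for all $n$ and $x$. We work on the intersection of these events.

Any $y$ contributing to $\nu(z)$ has distance at least $r$ from $x$, and $B$ lies in a segment of length $2r+2$. So Lemma 4.1(c) gives $\max\nu\le CD^Cw^{-1/3}$.

We show by induction on $n$ that (4.2) holds for $S_n$ and that $\psi_{S_n}\in[1/(2D),2D]$. The set $S_1$ is empty. For the induction step, note that $\psi_{S_n}/\psi_{S_{n-1}}$ is everywhere a convex combination of 1 and the values of $\psi_{S_n}$ on $T_{n-1}$. Hence $\psi_{S_n}\in[1/(2D^2),2D^2]$. By Lemma 4.1(a),
$$Q=\langle\nu\psi_S,g_S(\nu\psi_S)\rangle\le CD^C(w^{-1/9}+L/N)\le N^{-3\kappa},$$
if $\delta$ is small and $w$ is large. Now (4.3) gives (4.2), and (4.2) restores the bounds $1/(2D)$ and $2D$. □

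4.3. *A one-sided Harnack inequality.*

LEMMA 4.3. *Let $S=S(0,n)$ with $L\le n\le2L$, and let $s$ be an integer with $N^{3/4}\le s\le\ell$. Then $K_{0,n}\prec N/L$. Furthermore, for $x\in S$ with $x_1\ge n-s$ and $y\in T_1$,*
$$G_S(y,x)\prec\frac sN\,(G_S\eta^+)(y).\tag{4.4}$$

PROOF. Let $\varphi=G_S\eta^+/\psi_S$ be the voltage between the faces. Its energy $K_{0,n}$ is at most that of $z\mapsto z_1/n$, which is $\prec N/L$ by Proposition 4.2.

Let $z\in T_{n-2s}$. Since $s^{-1/3}\le s/N$, Lemma 4.1(c) gives $g_S(x,z)\prec s/N$.

We claim that w.h.p. $\varphi(z)\ge1/2$. Otherwise the maximum principle yields a path from $z$ to the left face on which $\varphi<1/2$. This path has at least $s$ vertices between the levels $n-3s$ and $n-2s$. On them, the function $v(z')=z_1'/n-\varphi(z')$ is at least $1/4$. But $v$ vanishes on both faces, and $\mathcal E(v)\prec N/L$. By (4.1) and Lemma 4.1(a), the squared mean of $v$ over any $s$ such vertices is $\prec s/L\le2N^{-0.03}$. This proves the claim.

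Both $g_S(x,\cdot)$ and $\varphi$ are harmonic in $S(0,n-2s)$ and vanish on $T_0$. The maximum principle gives $g_S(x,y)\prec(s/N)\varphi(y)$. Multiplying by $\psi_S(x)\psi_S(y)$ yields (4.4). □

**5. Homogenization.** We assume $(\mathrm M_p)$ with $p\ge6d$. Then the conductances $c$ on $\mathbb Z^d$ are stationary, ergodic and reflection invariant in law, and $c^{\pm1}\in L^{2d}$. We write $c(x,i)=c_{x,x+e_i}$, and similarly for flows. A *circulation* in a cube is a divergence-free flow supported on edges inside the cube.

The next lemma is the usual duality between voltages and currents. As in [1], the moment bounds replace uniform ellipticity.

LEMMA 5.1. *One has $0<\sigma<\infty$. For every $\varepsilon>0$ there are $m$ and a bounded local random circulation $\vartheta$ in $\Lambda=\{0,\dots,m-1\}^d$ with*
$$m^{-d}E\sum_{x\in\Lambda}\sum_i\frac{(\delta_{i1}+\vartheta(x,i))^2}{c(x,i)}\le\frac1\sigma+\varepsilon.\tag{5.1}$$

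PROOF. Taking $f=0$ in (1.2) gives $\sigma\le Ec$, and the Cauchy–Schwarz inequality gives $\sigma\ge1/Ec^{-1}$. Let $\chi$ be the minimizer of (1.2) in the closure of the gradients in $L^2(c\,dP)$, and let $j=c(e_1+\chi)/\sigma$. By the Euler–Lagrange equation and reflection symmetry, $j$ is a stationary divergence-free flow with
$$Ej=e_1,\qquad E\sum_ij(0,i)^2/c(0,i)=1/\sigma.$$
Define $s<2<q$ by $1/s=1/2+1/(4d)$ and $1/q=1/2-1/(4d)$. By Hölder's inequality, $j\in L^s$.

Let $m\to\infty$ through powers of 2, and use normalized norms on $\Lambda$. Take a smooth $\zeta:(0,1)^d\to[0,1]$ with compact support. Put
$$\vartheta_0(x,i)=\zeta(x/m)(j(x,i)-\delta_{i1}),\qquad F=m\operatorname{div}\vartheta_0.$$
Then $F$ has sum zero. It is a sum of the centered stationary fields $j(\cdot-e_i,i)-\delta_{i1}$ multiplied by difference quotients of $\zeta$. Let $F_k$ be the average of $F$ over dyadic cubes of side $2^k$. By the ergodic theorem, almost surely $\|F\|_s$ stays bounded, and $\|F_k\|_s\to0$ when $2^k/m$ is fixed.

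On each dyadic cube of side $2^k$, the function $F_{k-1}-F_k$ has sum zero and is constant on the $2^d$ subcubes. Moving mass along straight lines writes it as the divergence of a flow in that cube, bounded by $C2^k$ times its largest absolute value there. Summing over $k$ and dividing by $m$ gives a flow $\vartheta_1$ in $\Lambda$ with the same divergence as $\vartheta_0$, and
$$\|\vartheta_1\|_q\le C\sum_k\frac{2^k}m\|F_{k-1}\|_q\le C\sum_k\Big(\frac{2^k}m\Big)^{1/2}\|F_{k-1}\|_s\longrightarrow0.$$
By Hölder's inequality, the normalized energy of $\vartheta_1$ tends to zero. By convexity, that of $e_1+\vartheta_0=\zeta j+(1-\zeta)e_1$ is asymptotically at most $\sigma^{-1}+Ec^{-1}\int(1-\zeta)$.

Since $\vartheta_0-\vartheta_1$ is a circulation and $\zeta$ is arbitrary, the minimal normalized energy over circulations has upper limit at most $1/\sigma$ almost surely. It is bounded by the spatial average of $1/c(x,1)$, which is uniformly integrable. So the same upper limit holds in expectation. Finally, fix a large $m$ and approximate the minimizer by a bounded local function with values in the finite-dimensional space of circulations. □

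PROPOSITION 5.2. *Let $\mathcal A(S)$ denote the event (4.2). As $w\to\infty$,*
$$E[K_{0,\ell};\mathcal A(S(0,\ell))]\le(\sigma+o(1))N/\ell.\tag{5.2}$$
*For $S=S(-L,\ell)$ and $u$ uniform on $T_0$,*
$$E[\langle u,g_Su\rangle;\mathcal A(S)]\le(1+o(1))\ell/(\sigma N).\tag{5.3}$$

PROOF. On $\mathcal A(S)$ we may, up to a factor $1+o(1)$, replace $c^S_{xy}$ by
$$c'_{xy}=W_{xy}\psi_{S^x}(x)\psi_{S^y}(y),$$
with the factor 1 for an endpoint on a face. The expectations of $(c')^{\pm1}$ are bounded. At distance more than $r+1$ from the faces, the joint law of $c'$ and the nearby environment is the same as on $\mathbb Z^d$. There, $(c')^{\pm1}\to c^{\pm1}$ in $L^1$ as $r\to\infty$, by $(\mathrm M_p)$. As $r=o(\ell)$, the other edges form a negligible fraction.

For (5.2), apply Dirichlet's principle to the function equal to $(x_1+f\circ\tau_x)/\ell$ in $S(0,\ell)$ and to 0 and 1 on the faces, with $f$ nearly optimal in (1.2).

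For (5.3), start from the constant flow $e_1/N$ between $T_0$ and $T_\ell$. Cover all but a fraction $o(1)$ of this region by disjoint cubes of side $m$ away from the right face. In each cube, add the corresponding translate of $\vartheta/N$ from Lemma 5.1. The result is a unit flow from $u$ to the right face, and Thomson's principle and (5.1) give the claim. □

**6. The localization length.**

6.1. *The transient phase.*

PROPOSITION 6.1. *There is $p_0=p_0(d)$ such that under $(\mathrm M_{p_0})$, uniformly in $n>L$,*
$$E[-\log(M_{n+\ell}/M_n)]\le(1+o(1))\frac{\ell}{2\sigma N}\quad\text{as }w\to\infty.$$

PROOF. Abbreviate
$$U=U_{n+\ell},\quad S=S(n-L,n+\ell),\quad\nu=\nu_n,\quad R=\langle\nu,\psi_U\rangle,\quad Q=\langle\nu,G_U\nu\rangle.$$
By (2.6), $R=M_{n+\ell}/M_n$.

First we show that $\nu$ is spread out. Let $S'=S(n-L,n)$. Splitting paths at their last visit to $T_{n-L}$ gives, for $x\in S'$,
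$$G_{U_n}(o,x)=\sum_{y\in T_{n-L}}G_{U_n}(o,y)W_{y,y+e_1}G_{S'}(y+e_1,x).$$
The same sum, with $(G_{S'}\eta^+)(y+e_1)$ as its last factor, equals $M_n$. Applying (4.4) term by term with $s=\lceil N^{3/4}\rceil$ yields
$$\max\nu\prec N^{-1/4}.\tag{6.1}$$

Next we remove the part of the tube behind $S$. For $y\in T_{n-L}$, put
$$k(y)=W_{y,y+e_1}(G_S\eta^+)(y+e_1),\qquad\mu(y)=W_{y,y+e_1}(G_S\nu)(y+e_1).$$
By Lemma 4.3 with $s=\ell$, we have $\mu\le tk$ with $t\prec\ell/N$, and $K:=\sum_yk(y)\prec N/L$.

The boundary field of $U$ comes from $T_{n+\ell}$ only. Hence $k$ is the boundary field $\check\eta$ of $U\setminus S$ given $\mathcal F_S$, and
$$Y:=\langle k,\psi_U\rangle=\langle k,G_Uk\rangle.$$
Lemma 2.2 gives $Ee^{Y/2-K}\le1$, so $Y\prec N/L$. Put $R_0=\langle\nu,\psi_S\rangle$. Block inversion now yields
$$Q-\langle\nu,G_S\nu\rangle=\langle\mu,G_U\mu\rangle\le t^2Y\prec\frac\ell N\cdot\frac\ell L,\tag{6.2}$$
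$$|R-R_0|=|\langle\mu,\psi_U-1\rangle|\le t(Y+K)\prec\frac\ell L.\tag{6.3}$$

Let $\rho=\nu\psi_S/R_0$, and let $u$ be uniform on $T_n$. Then $\langle\nu,G_S\nu\rangle=R_0^2\langle\rho,g_S\rho\rangle$. By (6.1), Proposition 4.2 and Lemma 4.1,
$$\langle\rho-u,g_S(\rho-u)\rangle\prec N^{-1/12},\qquad\langle u,g_Su\rangle\prec\ell/N.\tag{6.4}$$
Since $\ell/N\sim N^{-0.05}$, it follows that $Q\prec\ell/N$. Then (2.5) gives $|R-1|\prec(\ell/N)^{1/2}$, and (6.3) shows that $R_0=1+o(1)$ w.h.p.

Combining these bounds, we obtain, for $p_0$ large, an event $\mathcal B\subset\mathcal A(S)$ with $P[\mathcal B^c]=O(N^{-6})$ on which
$$|R-1|+\sqrt Q\le N^{-0.024},\qquad Q\le(1+o(1))\langle u,g_Su\rangle+o(\ell/N).$$
The error terms are deterministic and independent of $n$. On $\mathcal B$, Taylor's formula gives
$$e^{-(R-1)-Q/2}=1-\log R-Q/2+O(N^{-0.072}).$$
By Lemma 2.2, the left-hand side has expectation at most 1. Together with (5.3), this shows
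$$E[-\log R;\mathcal B]\le\tfrac12E[Q;\mathcal B]+P[\mathcal B^c]+O(N^{-0.072})\le(1+o(1))\frac\ell{2\sigma N}.$$

Finally, for $z\in T_n$, the value $\psi_U(z)$ is at least the product of $W_{x,x+e_1}/(2\beta_x)$ along the straight line from $z$ to $T_{n+\ell}$. Hence $E[(-\log R)_+^2]\le C(N\ell)^2\le CN^4$. By the Cauchy–Schwarz inequality, $\mathcal B^c$ contributes at most $O(N^{-1})$. □

PROOF OF THEOREMS 1.1(a) AND 1.2. By Propositions 3.1 and 3.2, $(\mathrm M_{p_0})$ holds, and $0<\sigma<\infty$ by Lemma 5.1. Summing Proposition 6.1 over consecutive blocks of $\ell$ levels gives $\gamma_w\le(1+o(1))/(2\sigma N)$.

For the opposite bound, let $\mathcal A=\mathcal A(S(0,\ell))$. By (2.7), the Cauchy–Schwarz inequality and (5.2),
$$\ell\gamma_w\ge\frac{P[\mathcal A]^2}{E[2K_{0,\ell}+1;\mathcal A]}\ge(1-o(1))\frac\ell{2\sigma N}.$$
Since $\xi_w=1/(2\gamma_w)$, this proves (1.3). □

6.2. *The recurrent phase.* Consider a segment $S$ with deterministic weights and conductance $K$ between its faces. Put $\chi=G_S\eta^-$. At unit voltage, the current through an edge $e=(x,y)$ inside $S$ is
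$$I_e=W_e(\chi(x)\psi_S(y)-\chi(y)\psi_S(x)).$$
Let $v\ge W_e$ and $(\check\eta_x,\check\eta_y)$ be the weight and the boundary field of $\{x,y\}$ given $\mathcal F_{S\setminus\{x,y\}}$. Put
$$b=\check\eta_x+\check\eta_y,\qquad\omega_e=E[b(1+v+b)^2].$$

LEMMA 6.2. *With an absolute constant $c_0>0$, one has $\partial EK/\partial W_e\ge c_0(EI_e)^2/\omega_e$.*

PROOF. The mean $EK$ is the covariance of $\langle\eta^-,\psi_S\rangle$ and $\langle\eta^+,\psi_S\rangle$. By Theorem 2.1(d), it is a smooth function of the weights. The law of $\beta_{S\setminus\{x,y\}}$ does not depend on $W_e$. Let $E'$ denote the conditional expectation given these variables.

Let $(\alpha_x,\alpha_y)$ be the part of $\check\eta$ that comes from $\eta^-$. Put
$$\delta=\alpha_x\check\eta_y-\alpha_y\check\eta_x,\qquad\Gamma=E'G_S(x,y),\qquad\lambda=\check\eta_x\check\eta_y/b^2.$$
On $\{x,y\}$ we have $\chi=G_S\alpha$, $\psi_S=G_S\check\eta$ and $(E'G_S)\check\eta=1$. Also, $K-\langle\alpha,G_S(\check\eta-\alpha)\rangle$ is determined by the conditioning and does not depend on $W_e$. Computing with $2\times2$ matrices gives
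$$E'I_e=\frac{W_e}v\,\delta\,\Gamma,\qquad E'K=\frac{\delta^2\,\Gamma}{\lambda b^2}+\text{terms not depending on }W_e.\tag{6.5}$$

To find $\Gamma$, let $m\sim\mathrm{IG}(b)$ be the weighted mean (2.4). Put $h=\frac12\log(\psi_S(x)/\psi_S(y))$ and $\varkappa=v+\lambda b/m$. Changing variables in Theorem 2.1(d) shows that, given $m$, the variable $Z=2\sinh h$ has the density
$$\sqrt{\varkappa/2\pi}\;e^{-\varkappa Z^2/2}\Big(1+\frac{\check\eta_x-\check\eta_y}b\tanh h\Big).$$
Moreover, $\psi_S(x)\psi_S(y)=m^2\big(\cosh h+\frac{\check\eta_x-\check\eta_y}b\sinh h\big)^{-2}$. Averaging over the sign of $Z$ gives
$$1+\Gamma=E'[\psi_S(x)\psi_S(y)]=E'\Big[\frac{m^2\varkappa}{\varkappa+\lambda Z_0^2}\Big],$$
where $Z_0$ is an independent standard normal variable.

In particular, $\Gamma\le E'm^2-1=1/b$, so $|E'I_e|\le|\delta|/b$. Differentiate in $v$ and restrict to the event $m\ge1$, $1\le|Z_0|\le2$. Since $E'[m^2;m\ge1]\ge1/b$, (6.5) yields
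$$\frac{\partial E'K}{\partial W_e}=\frac{\delta^2}{b^2}E'\Big[\frac{m^2Z_0^2}{(\varkappa+\lambda Z_0^2)^2}\Big]\ge\frac{c_0\,\delta^2}{b^3(1+v+b)^2}\ge\frac{c_0(E'I_e)^2}{b(1+v+b)^2}.$$
The claim follows from Fatou's lemma and the Cauchy–Schwarz inequality. □

PROOF OF THEOREM 1.1(b). Fix $W<W'<W_c$, and let $S=S(0,w)$. Give the weight $s\in[W,W']$ to the edges $(x,x+e_1)$ with $w/3\le x_1\le2w/3$, and the weight $W$ to all other edges. Let $\Phi(s)=EK_{0,w}$. Let $\bar\omega$ be the supremum of $\omega_e$ over the modified edges and over $s$.

We claim that $\bar\omega\to0$ as $w\to\infty$. For an endpoint $x$ of a modified edge, $S$ contains the box $B$ of radius $\lfloor w/4\rfloor$ around $x$. By the martingale property and Lemma 2.3, $E\min\{\psi_S(x),1\}$ is at most $E\min\{\psi_B(x),1\}$ computed with the constant weight $W'$. This tends to zero, since $W'<W_c$. So the weighted mean $m\sim\mathrm{IG}(b)$ tends to zero in probability, uniformly in $e$ and $s$, and hence so does $b$. By Theorem 2.1(a), (b), we have $v+b\le E'[2\beta_x+2\beta_y]$. Thus $v+b$ has bounded moments of all orders, and the claim follows.

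The currents through the $N$ edges between two consecutive levels add up to $K_{0,w}$. Lemma 6.2 and the Cauchy–Schwarz inequality therefore give, for large $w$,
$$\Phi'(s)\ge\frac{c_0w}{4N\bar\omega}\,\Phi(s)^2.$$
Integrating $-(1/\Phi)'$ over $[W,W']$ yields $w\Phi(W)\le4N\bar\omega/(c_0(W'-W))$. By (2.7) for segments of length $w$ and Jensen's inequality,
$$\xi_w\le w\Phi(W)+w/2=o(N).\qquad\square$$

## REFERENCES

[1] ANDRES, S., DEUSCHEL, J.-D. and SLOWIK, M. (2015). Invariance principle for the random conductance model in a degenerate ergodic environment. *Ann. Probab.* **43**.

[2] ANGEL, O., CRAWFORD, N. and KOZMA, G. (2014). Localization for linearly edge reinforced random walks. *Duke Math. J.* **163**.

[3] BERGER, Q., LEGRAND, A., POUDEVIGNE, R. and SABOT, C. Some integrability properties of the vertex reinforced jump process in the weak disorder phase. Preprint.

[4] BENJAMINI, I., PEMANTLE, R. and PERES, Y. (1998). Unpredictable paths and percolation. *Ann. Probab.* **26**.

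[5] DISERTORI, M., MERKL, F. and ROLLES, S. W. W. (2014). Localization for a nonlinear sigma model in a strip related to vertex reinforced jump processes. *Comm. Math. Phys.* **332**.

[6] DISERTORI, M., SABOT, C. and TARRÈS, P. (2015). Transience of edge-reinforced random walk. *Comm. Math. Phys.* **339**.

[7] DISERTORI, M., SPENCER, T. and ZIRNBAUER, M. R. (2010). Quasi-diffusion in a 3D supersymmetric hyperbolic sigma model. *Comm. Math. Phys.* **300**.

[8] EFETOV, K. B. and LARKIN, A. I. (1983). Kinetics of a quantum particle in a long metallic wire. *Sov. Phys. JETP* **58**.

[9] ERDŐS, L., KNOWLES, A. and YAU, H.-T. (2013). Averaging fluctuations in resolvents of random band matrices. *Ann. Henri Poincaré* **14**.

[10] LUPU, T., SABOT, C. and TARRÈS, P. (2020). Fine mesh limit of the VRJP in dimension one and Bass–Burdzy flow. *Probab. Theory Related Fields* **177**.

[11] MERKL, F. and ROLLES, S. W. W. (2005). Edge-reinforced random walk on a ladder. *Ann. Probab.* **33**.

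[12] MERKL, F. and ROLLES, S. W. W. (2009). Edge-reinforced random walk on one-dimensional periodic graphs. *Probab. Theory Related Fields* **145**.

[13] POUDEVIGNE-AUBOIRON, R. (2024). Monotonicity and phase transition for the VRJP and the ERRW. *J. Eur. Math. Soc.* **26**.

[14] RAPENNE, V. About the asymptotic behaviour of the martingale associated with the vertex reinforced jump process on trees and $\mathbb Z^d$. Preprint.

[15] SABOT, C. and TARRÈS, P. (2015). Edge-reinforced random walk, vertex-reinforced jump process and the supersymmetric hyperbolic sigma model. *J. Eur. Math. Soc.* **17**.

[16] SABOT, C., TARRÈS, P. and ZENG, X. (2017). The vertex reinforced jump process and a random Schrödinger operator on finite graphs. *Ann. Probab.* **45**.

[17] SABOT, C. and ZENG, X. (2019). A random Schrödinger operator associated with the vertex reinforced jump process on infinite graphs. *J. Amer. Math. Soc.* **32**.

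[18] THOULESS, D. J. (1977). Maximum metallic resistance in thin wires. *Phys. Rev. Lett.* **39**.
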